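\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cS}{\mathcal S}
\newcommand{\tH}{\tilde H}
\newcommand{\tom}{\tilde\omega}
\newcommand{\e}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\vip}{\vskip.2cm}

\begin{document}

\title[Propagation of chaos for the inviscid vortex model]{Propagation of chaos for the 2D inviscid vortex model with circulations of both signs}
\author{Claude}
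\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Helmholtz--Kirchhoff system of $N$ point vortices with circulations of both signs, with neither noise nor cut-off, on the torus or in a smooth simply connected domain. We prove that its empirical vorticity converges, on every time interval, to the solution of the 2D Euler equation, for any bounded initial vorticity. This holds for all chaotic initial laws with bounded entropy. It also holds for any well-prepared configuration after a random perturbation of size $e^{-o(N)}$. For independent initial data and a Lipschitz velocity, the error is $O(\sqrt{\log N/N})$, and for smooth flows the fluctuations are Gaussian. For local Gibbs initial data, chaos propagates at the level of the paths.

The difficulty is that vortices of opposite signs can form tight dipoles, whose energy is not bounded from below. We show that this loss of coercivity is measured by a sum of logarithms of nearest-neighbour distances. By Liouville's theorem, this sum is too large only on a set of initial configurations of volume $e^{-cN^2}$.
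\end{abstract}

\maketitle

\section{Introduction}

This paper derives the 2D Euler equation from the deterministic dynamics of point vortices, with no condition on the signs of their circulations.

\vip
\paragraph{\bf The particle system.}
Let $D$ be either the torus $\T^2=\R^2/\mathbb Z^2$ or a bounded simply connected domain of $\R^2$ with $C^\infty$ boundary. Let $G$ be the Green function of $-\Delta$, with zero mean in the first case and Dirichlet condition in the second. With $x^\perp=(-x_2,x_1)$, put
\[
K(x,y)=-\nabla_x^\perp G(x,y),\qquad R(x)=\lim_{y\to x}\Big(G(x,y)+\frac{\log|x-y|}{2\pi}\Big),\qquad k=-\frac12\nabla^\perp R .
\]
We consider $N$ vortices with positions $x_i(t)\in D$ and fixed circulations $m_i/N$, where $m_i\in[-A,A]$. They move according to
\begin{equation}\label{ps}
\dot x_i=\frac1N\sum_{j\ne i}m_jK(x_i,x_j)+\frac{m_i}Nk(x_i),\qquad i=1,\dots,N .
\end{equation}
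The last term is the action of the wall on a single vortex, and it vanishes on the torus. The empirical vorticity and its velocity field are
\[
\omega^N_t=\frac1N\sum_{i=1}^Nm_i\delta_{x_i(t)},\qquad u^N_t=\frac1N\sum_{i=1}^Nm_iK(\cdot,x_i(t)).
\]

\vip
\paragraph{\bf The vorticity equation.}
The expected limit is the Euler equation
\begin{equation}\label{euler}
\partial_t\omega+u\cdot\nabla\omega=0,\qquad u_t(x)=\int_DK(x,y)\omega_t(y)\,dy .
\end{equation}
It is globally well posed for $\omega_0\in L^\infty(D)$, by Yudovich's theorem \cite{Yu}.

\vip
\paragraph{\bf Origin of the problem.}
Vortices of both signs in a container form the model on which Onsager \cite{On49} based his statistical theory of 2D flows. The passage from \eqref{ps} to \eqref{euler} is what makes that theory a theory of the Euler equation. It is also the convergence problem for the point vortex method.

Fournier, Hauray and Mischler \cite{FHM} solved the analogous problem when independent Brownian motions are added to \eqref{ps}. They allow both signs and any viscosity, provided it is positive. They point out that without viscosity, the known convergence towards weak solutions, due to Schochet \cite{Sc}, does not give propagation of chaos. Since then the inviscid problem has been solved for circulations of one sign. To our knowledge, it has remained open for both signs, even for smooth data.

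\vip
\paragraph{\bf Main result.}
Assume, as in \cite{FHM}, that the initial law of the vortices is chaotic and has bounded entropy per particle. Assume also that the limit vorticity $\omega_0$ is bounded. We prove that for all $T>0$ and $p<2$,
\[
\sup_{t\le T}\|u^N_t-u_t\|_{L^p(D)}\longrightarrow0\qquad\hbox{in probability.}
\]
For independent initial data the rate is a power of $N$. If $u$ is Lipschitz, the rate is $\sqrt{\log N/N}$, which is the size of the sampling error at time $0$.

Very little randomness is needed. Behind these statements is a deterministic stability estimate, Theorem \ref{th:main}. Its error term exceeds $\e$ only on a set of initial configurations of volume $C^Ne^{-c\e N^2}$, and this set does not depend on the Euler solution. Thus any well-prepared configuration, for instance a grid, gives a convergent method once its points are moved at random by a distance $e^{-o(N)}$.

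\vip
\paragraph{\bf Chaos and limit trajectories.}
For the sampling of $\omega_0$ by its positive and negative parts, we obtain entropic chaos. For smooth flows, $\omega^N-\omega$ follows the linearized Euler equation up to an error $\log N/N$, which gives a central limit theorem. Finally, for local Gibbs initial data, most vortices follow the characteristics of the Euler flow, so that chaos holds for the paths. Every smooth vorticity which is constant on the boundary can be sampled in this way.

\vip
\paragraph{\bf An overview of the proof.}
We spread each vortex over a disc whose radius $r_i$ is a fraction of the distance to its nearest neighbour or to the wall, and is at most $N^{-1/2}$. Let $v^N$ be the resulting velocity field. It has two properties which do not depend on the signs.
\begin{itemize}
\item[(1)] The mean of $v^N$ over the $i$-th disc is exactly $\dot x_i$. Hence $v^N$ solves the Euler equation up to an error which is controlled by its own energy.
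\item[(2)] Its energy equals the Hamiltonian plus $(2\pi N^2)^{-1}\sum_im_i^2\log(1/r_i)$, up to $O(1/N)$.
\end{itemize}
The only obstruction to a weak--strong stability argument is therefore the possible growth of $\cS=\sum_i\log(N^{-1/2}/r_i)$. When all circulations have the same sign, $\cS$ is controlled by the energy. With both signs it is not, because a shrinking dipole releases an unlimited amount of energy.

We control $\cS$ by volume instead. Its supremum along the flow has an exponential moment of size $C^N$ under the Lebesgue measure, whereas it does harm only when it reaches the size $N^2$. This gap between $N$ and $N^2$ replaces the dissipation of entropy used in \cite{FHM}.

\vip
\paragraph{\bf Already known results.}
Schochet \cite{Sc} considered both signs on the torus with randomized initial data. He obtained convergence of a subsequence to some weak solution. Goodman, Hou and Lowengrub \cite{GHL} proved convergence for smooth flows when the vortices start on a grid. Hauray \cite{Ha} treated bounded vorticities, under a condition on the minimal distance which independent samples do not satisfy. In these last two works the vortices stay well separated.

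For one sign, the problem was solved by Serfaty \cite{Se} with the modulated energy (see also \cite{Du}) and by Jabin and Wang \cite{JW} with the relative entropy. Rosenzweig \cite{Ro} reached bounded vorticities; see the survey \cite{Ro2}. The duality method of \cite{BDJ} also covers identical vortices, and has recently been pushed further for second order systems \cite{DJ,NN}. These results use the positivity of the energy, or the symmetry of the interaction between identical particles. For both signs, rates were obtained by Wynter \cite{Wy} and by Feng and Wang \cite{FW}, with a positive viscosity. Gaussian fluctuations for the viscous model are proved in \cite{WZZ}.

Each of our tools has a history. Smearing charges at the nearest-neighbour distance goes back to Onsager \cite{On39}. Nearest-neighbour distances govern the study of the two-component plasma at equilibrium \cite{GP,LSZ}, and they are used in \cite{Se}, whose relative energy strategy we follow. Liouville's theorem was used to exclude collisions in \cite{DP,MP,Do}, and to exclude concentration in \cite{Sc}. Comparison with smooth solutions is the idea behind the dissipative solutions of Lions \cite{Li}. The entropy bound of Section \ref{sec:paths} adapts an argument of \cite{JW}. What is new is the quantitative combination of (1), (2) and the volume estimate, and its consequences.

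\vip
\paragraph{\bf The whole plane, and other open cases.}
We do not treat $D=\R^2$, the setting of \cite{FHM}. There the Lebesgue measure is infinite and dipoles can escape. We prove chaos for the paths only for local Gibbs data. We do not know whether the exceptional set in Theorem \ref{th:main} can be removed, and we do not consider a viscosity tending to $0$ with $N$.

\section{Statement of the main results}

\subsection{Notation}
Let $d(x)$ be the distance from $x$ to $\partial D$. On the torus, $d\equiv+\infty$ and all boundary conditions are void. We denote by $\lambda$ the normalized Lebesgue measure on $D$. We write $Gf$ and $Kf$ for the integral operators with kernels $G$ and $K$, and $[f]_B$ for the mean of $f$ over $B$.

Let $N\ge2$, let $M=(m_i)\in[-A,A]^N$, and let $X=(x_i)$ be a configuration of distinct points of $D$. We set
\[
r_i=\frac14\min\Big\{N^{-1/2},\ d(x_i),\ \min_{j\ne i}|x_i-x_j|\Big\},\qquad B_i=B(x_i,r_i).
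\]
The discs $B(x_i,2r_i)$ are disjoint and contained in $D$. We define
\[
\tom^N=\frac1N\sum_im_i\frac{\one_{B_i}}{\pi r_i^2},\qquad v^N=K\tom^N,\qquad \cS(X)=\sum_i\log\frac{N^{-1/2}}{r_i}\ge0 .
\]
The distance between a solution of \eqref{ps} and a solution of \eqref{euler} is measured by
\[
\cE_t=\|v^N_t-u_t\|_{L^2(D)}^2 .
\]
It controls the true velocity: by Lemma \ref{lem:smear} below,
\begin{equation}\label{Lp}
\|u^N_t-u_t\|_{L^p(D)}^2\le C_p\Big(\cE_t+\frac1N\Big),\qquad 1\le p<2 .
\end{equation}

\subsection{Entropy and chaos}
We write $\Ent(\cdot\,|\,\cdot)$ for the relative entropy. Let $F$ be the law of a random pair $(M,X)$, and let $F^M$ be the conditional law of $X$ given $M$. Following \cite{FHM}, we define the partial entropy per particle by
\[
\tH(F)=\frac1N\,\E\big[\Ent(F^M|\lambda^{\otimes N})\big]\ge0 .
\]
The entropy inequality, applied conditionally on $M$, gives for any function $\Xi\ge0$
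\begin{equation}\label{entineq}
\E\,\Xi(M,X)\le N\tH(F)+\sup_M\log\int e^{\Xi(M,\cdot)}\,d\lambda^{\otimes N}.
\end{equation}

A sequence of symmetric laws $F^N$ on $E^N$ is \emph{$g$-chaotic} if the empirical measure converges in probability to $g$. Equivalently, each $j$-particle marginal converges weakly to $g^{\otimes j}$, see \cite{Sz}. When $E=[-A,A]\times\overline D$, the sequence is \emph{entropically $g$-chaotic} if moreover $\tH(F^N)\to\tH(g)$, see \cite{FHM,HM}.

\subsection{The Euler equation}
We use the following classical facts \cite{Yu,MP,Li}. For $\omega_0\in L^\infty(D)$, equation \eqref{euler} has a unique bounded solution. It is transported by the measure-preserving flow $\Phi_t$ of $u$. It is continuous in time with values in $L^p$ for $p<\infty$, and $\|u_t\|_{L^2}$ is constant. It is smooth if $\omega_0\in C^\infty(\overline D)$.

We call a bounded solution \emph{Lipschitz} if $\nabla u\in L^1_{loc}([0,\infty);L^\infty(D))$. If $u$ and $\bar u$ come from bounded solutions and the second is Lipschitz, then for $s\le t$
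\begin{equation}\label{L2stab}
\|u_t-\bar u_t\|_{L^2}^2\le\|u_s-\bar u_s\|_{L^2}^2\exp\Big(2\int_s^t\|\nabla\bar u_\tau\|_{L^\infty}d\tau\Big).
\end{equation}
We also need the logarithmic estimate (see for instance \cite{KS})
\begin{equation}\label{logest}
\|\nabla Kf\|_{L^\infty}\le C(1+\|f\|_{L^\infty})\log(e+\|f\|_{C^1}).
\end{equation}

\subsection{The stability estimate}
Fix $T>0$ and the circulations. For an initial configuration $X$, we put
\[
\Sigma(X)=\sup_{t\le T}\cS(X(t)),
\]
with $\Sigma(X)=+\infty$ if the solution of \eqref{ps} does not exist on $[0,T]$. This function does not involve the Euler equation.

\begin{thm}\label{th:main}
(i) There are $c,C>0$, depending only on $D$ and $A$, such that for all $N\ge2$, $T>0$ and $M\in[-A,A]^N$,
\begin{equation}\label{expmom}
\int_{D^N}e^{c\Sigma}\,d\lambda^{\otimes N}\le(1+T)\,C^N .
\end{equation}
In particular $\lambda^{\otimes N}\{\Sigma\ge\e N^2\}\le(1+T)C^Ne^{-c\e N^2}$ for all $\e>0$.

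(ii) Let $\omega$ be a bounded solution of \eqref{euler}, and let $X$ satisfy $\Sigma(X)<\infty$. Set
\begin{equation}\label{delta}
\delta=\cE_0+\frac1N+\frac{\Sigma(X)}{N^2}.
\end{equation}
There are $C$ and $\alpha\in(0,1]$, depending only on $D$, $A$, $T$ and $\|\omega_0\|_{L^\infty}$, such that
\[
\sup_{t\le T}\cE_t\le C(\delta+\delta^\alpha).
\]

(iii) If the solution is Lipschitz, then, with $C$ depending only on $D$, $A$ and $\|\omega_0\|_{L^\infty}$,
\[
\cE_t\le C\delta\,\exp\Big(C\int_0^t(1+\|\nabla u_s\|_{L^\infty})\,ds\Big),\qquad t\le T .
\]
\end{thm}

In the next three statements, $\omega$ is a bounded solution and $\alpha$ is the exponent of (ii). One may take $\alpha=1$ when the solution is Lipschitz.

\begin{cor}\label{cor:random}
Let the initial data be random, with a law $F_0^N$ such that $\tH(F^N_0)<\infty$. Then \eqref{ps} has a.s. a global solution, and
\[
\E\sup_{t\le T}\cE_t\le C(\delta_N+\delta_N^\alpha),\qquad \delta_N=\E\,\cE_0+\frac{1+\tH(F_0^N)}N .
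\]
\end{cor}

The entropy per particle may thus be as large as $o(N)$. This has the following consequence.

\begin{cor}\label{cor:jitter}
Let $Y=(y_i)$ be any configuration of distinct points, and let $\cE(Y)$ be the corresponding value of $\cE_0$. Let $0<\eta\le\frac14\min_ir_i(Y)$. Choose the $x_i(0)$ independently and uniformly in the discs $B(y_i,\eta)$. Then
\[
\E\sup_{t\le T}\cE_t\le C(\delta_N+\delta_N^\alpha),\qquad \delta_N=\cE(Y)+\frac{\log(1/\eta)}N .
\]
\end{cor}

For example, cut $\T^2$ into $N$ equal squares $Q_i$ with centres $y_i$, and take $m_i=N\int_{Q_i}\omega_0$. The Poincar\'e inequality on each square gives $\cE(Y)\le C/N$.

\subsection{The result of propagation of chaos}
Let $g_0$ be a probability measure on $[-A,A]\times\overline D$. We assume that the symmetric initial laws $F_0^N$ satisfy
\begin{equation}\label{chaosini}
F^N_0\hbox{ is $g_0$-chaotic},\qquad\sup_N\tH(F_0^N)<\infty,\qquad\omega_0:=\int m\,g_0(dm,\cdot)\in L^\infty(D).
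\end{equation}
This holds for $F_0^N=g_0^{\otimes N}$ as soon as $\tH(g_0)<\infty$ and $\omega_0$ is bounded. We denote by $F^N_t$ the law of $(m_i,x_i(t))_{i\le N}$.

\begin{thm}\label{th:chaos}
Assume \eqref{chaosini}, and let $T>0$ and $1\le p<2$.

(i) We have $\sup_{t\le T}\|u^N_t-u_t\|_{L^p}\to0$ in probability. Moreover, for all $t\ge0$, $j\ge1$ and $\varphi_1,\dots,\varphi_j\in C_c^\infty(D)$,
\[
\E\prod_{l=1}^jm_l\,\varphi_l(x_l(t))\longrightarrow\prod_{l=1}^j\int_D\varphi_l\,\omega_t .
\]

(ii) If $F_0^N=g_0^{\otimes N}$, then
\[
\E\sup_{t\le T}\|u^N_t-u_t\|_{L^p}^2\le C_p\Big(\frac{\log N}N\Big)^\alpha .
\]

(iii) Let $\omega_0\in L^\infty(D)$ be nonzero, let $a=\|\omega_0\|_{L^1}$, and put
\[
g_t=a^{-1}\big(\delta_a\otimes\omega_t^+\,dx+\delta_{-a}\otimes\omega_t^-\,dx\big).
\]
If $F_0^N=g_0^{\otimes N}$, then $F_t^N$ is entropically $g_t$-chaotic for all $t\ge0$.
\end{thm}

\subsection{Fluctuations}
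Let $\omega_0\in C^\infty(\overline D)$, and let $\varphi\in C^\infty(\overline D)$ vanish on $\partial D$. We denote by $(\varphi^t_s)_{0\le s\le t}$ the solution of the adjoint linearized Euler equation
\begin{equation}\label{adjoint}
\partial_s\varphi^t_s+u_s\cdot\nabla\varphi^t_s+G\big(\nabla^\perp\omega_s\cdot\nabla\varphi^t_s\big)=0,\qquad\varphi^t_t=\varphi .
\end{equation}

\begin{thm}\label{th:clt}
With $\delta$ as in \eqref{delta},
\begin{equation}\label{linearization}
\sup_{t\le T}\big|\langle\omega^N_t-\omega_t,\varphi\rangle-\langle\omega^N_0-\omega_0,\varphi^t_0\rangle\big|\le C_\varphi\,\delta .
\end{equation}
Assume moreover \eqref{chaosini} with $F^N_0=g_0^{\otimes N}$. Then $\E\,\delta\le C\log N/N$, and any finite family of the variables $\sqrt N\langle\omega^N_t-\omega_t,\varphi\rangle$ converges in law to a centred Gaussian vector. Its covariance is that of the variables $m\,\varphi^t_0(x)$ under $g_0$.
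\end{thm}

\subsection{The paths of the vortices}
A \emph{local Gibbs law} is a probability measure of the form
\begin{equation}\label{gibbs}
g_0(dm,dx)=\varrho(dm)\,\frac{e^{mh_0(x)}}{Z(m)}\,dx,\qquad Z(m)=\int_De^{mh_0},
\end{equation}
where $\varrho$ is a probability measure on $[-A,A]$ and $h_0\in C^\infty(\overline D)$ vanishes on $\partial D$. Its vorticity $\omega_0$ is smooth. Let $\Phi_t$ be the corresponding Euler flow, and define $g_t$ by \eqref{gibbs} with $h_t=h_0\circ\Phi_t^{-1}$ in place of $h_0$.

\begin{thm}\label{th:paths}
Let $F_0^N=g_0^{\otimes N}$, with $g_0$ as in \eqref{gibbs}, and let $T>0$. Then
\[
\sup_N\ \sup_{t\le T}\ \Ent(F^N_t|g_t^{\otimes N})<\infty,
\]
and the sequence of random variables
\[
\sqrt{\frac N{\log N}}\ \frac1N\sum_{i=1}^N\sup_{t\le T}\big|x_i(t)-\Phi_t(x_i(0))\big|
\]
is tight. In particular $(m_i,(x_i(t))_{t\le T})_{i\le N}$ is chaotic, and its limit is the law of $(m,(\Phi_t(x))_{t\le T})$ under $g_0$.
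\end{thm}

\begin{rk}
Any $\omega_0\in C^\infty(\overline D)$ which equals a constant $b$ on $\partial D$ is the vorticity of a local Gibbs law (on the torus, take $b=0$). Indeed, choose $a_\pm>0$ with $a_+-a_-=b$, and define $h$ by $a_+e^h-a_-e^{-h}=\omega_0$. With $A=\int_D(a_+e^h+a_-e^{-h})$, take
\[
g_0=A^{-1}\big(a_+\delta_A\otimes e^h\,dx+a_-\delta_{-A}\otimes e^{-h}\,dx\big),\qquad h_0=h/A .
\]
\end{rk}

\subsection{Plan of the proof}
Section \ref{sec:prel} collects estimates on the Green function and on the smeared vortices. Point (i) of Theorem \ref{th:main} is proved in Section \ref{sec:close}, and points (ii) and (iii) in Section \ref{sec:stab}. In Section \ref{sec:init} we show that the initial energy is small. Theorem \ref{th:paths} is proved in Section \ref{sec:paths}, and the remaining statements in Section \ref{sec:concl}.

Constants $C$ and $c$, including those implicit in $O(\cdot)$, never depend on $N$ or on the configuration. In Sections \ref{sec:prel} and \ref{sec:close} they depend only on $D$ and $A$.

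\section{Green function and smeared vortices}\label{sec:prel}

\begin{lem}\label{lem:green}
(i) We have $|G(x,y)|\le C(1+|\log|x-y||)$, $|\nabla_xG(x,y)|\le C/|x-y|$, $R\le C$ and $|k|\le C/d$. In a domain, $2\pi R=\log d+O(1)$.

(ii) We have $2\pi(G(x,y)-R(x))=-\log\min\{|x-y|,d(x)\}+O(1)$.

(iii) The function $J(x,y)=|\nabla^\perp R(x)\cdot\nabla_xG(x,y)|$ belongs to $L^{4/3}(D^2)$.

(iv) If $h\in C^2(\overline D)$ vanishes on $\partial D$, then $\nabla h\cdot k$ and
\[
Q_h(x,y)=\tfrac12\big(\nabla h(x)\cdot K(x,y)+\nabla h(y)\cdot K(y,x)\big)
\]
are bounded by $C\|h\|_{C^2}$.
\end{lem}

\begin{proof}
On the torus, $R$ is constant and $G$ is an even function of $x-y$ which differs from $-(2\pi)^{-1}\log|x-y|$ by a smooth function near the diagonal. All the points follow.

In a domain, let $\Theta$ be a conformal map onto the unit disc. It extends to a smooth diffeomorphism of the closures. With $z=\Theta(x)$ and $\zeta=\Theta(y)$,
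\[
4\pi G(x,y)=\log(1+q),\qquad q=\frac{(1-|z|^2)(1-|\zeta|^2)}{|z-\zeta|^2},\qquad2\pi R(x)=\log\frac{1-|z|^2}{|\Theta'(x)|}.
\]
Here $q$ is comparable to $d(x)d(y)/|x-y|^2$, and $|d(x)-d(y)|\le|x-y|$. Hence
\[
2\pi G(x,y)=\log_+\frac{d(x)}{|x-y|}+O(1),\qquad\frac q{1+q}\le\frac{C\,d(x)}{d(x)+|x-y|}.
\]
Moreover
\[
4\pi\nabla_xG=\frac q{1+q}\Big(\nabla\log(1-|z|^2)-2\nabla_x\log|z-\zeta|\Big).
\]
This gives (i) and (ii).

Next, $\nabla^\perp R\cdot\nabla\log(1-|z|^2)=\nabla^\perp R\cdot\nabla\log|\Theta'|=O(1/d(x))$. Therefore
\[
J(x,y)\le\frac C{|x-y|\,(|x-y|+d(x))},\qquad\int_DJ(x,y)^{4/3}dy\le C\,d(x)^{-2/3},
\]
and (iii) follows.

Finally, the field $b=\nabla^\perp h$ is Lipschitz and tangent to $\partial D$. We have $2Q_h=b(x)\cdot\nabla_xG+b(y)\cdot\nabla_yG$ and $2\nabla h\cdot k=b\cdot\nabla R$. When $x$ and $y$ both move along $b$, the functions $\log(1-|z|^2)$, $\log(1-|\zeta|^2)$ and $\log|z-\zeta|$ have derivatives bounded by $C\|h\|_{C^2}$. This proves (iv).
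\end{proof}

The Hamiltonian of \eqref{ps} is
\[
\cH=\frac1{N^2}\Big(\sum_{i\ne j}m_im_jG(x_i,x_j)+\sum_im_i^2R(x_i)\Big).
\]
It is conserved, since $\dot x_i$ is orthogonal to $\nabla_{x_i}\cH$. Each $\dot x_i$ is also divergence free in $x_i$, so that the flow preserves the Lebesgue measure where it is defined.

We shall use the elementary formula
\begin{equation}\label{theta}
f(x)-[f]_{B(x,r)}=-\int\theta_r(x-y)\Delta f(y)\,dy .
\end{equation}
Here $\theta_r$ is the difference between the logarithmic potentials of a unit point mass and of the uniform probability on $B(0,r)$. It is nonnegative and supported in $\overline B(0,r)$, with $\int\theta_r=r^2/8$ and $|\nabla\theta_r(x)|\le1/(2\pi|x|)$.

\begin{lem}\label{lem:smear}
For any configuration of distinct points, the following hold.

(i) The right-hand side of \eqref{ps} equals $[v^N]_{B_i}$.

(ii) $\displaystyle\|v^N\|_{L^2}^2=\cH+\frac1{2\pi N^2}\sum_im_i^2\log\frac1{r_i}+O\Big(\frac1N\Big)$.

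(iii) $\|u^N-v^N\|_{L^p}\le C_pN^{-1/2}$ for $1\le p<2$.

(iv) $|\langle\omega^N-\tom^N,\varphi\rangle|\le C\|\Delta\varphi\|_{L^\infty}/N$ for $\varphi\in W^{2,p}(D)$, $p>1$.

(v) $N^{-1}\sum_ir_i\,[|w|]_{B_i}\le N^{-1/2}\|w\|_{L^2}$ for $w\in L^2(D)$.
\end{lem}

\begin{proof}
Off the diagonal, $\Delta_xG$ equals $0$ in a domain and $1$ on the torus. In both cases $K$ is harmonic in each variable there. For $j\ne i$, the mean of $K$ over $B_i\times B_j$ is thus $K(x_i,x_j)$.

On $B_i\times B_i$, write $G=-(2\pi)^{-1}\log|x-y|+G_0(x,y)$. The singular part of $K$ is antisymmetric and has zero mean. The regular part $-\nabla^\perp_xG_0$ is harmonic in each variable. Its mean is therefore its value at $(x_i,x_i)$, which is $k(x_i)$ because $G_0$ is symmetric. This proves (i).

By \eqref{theta}, the mean of $G$ over $B_i\times B_j$ is $G(x_i,x_j)+O(1/N)$ for $j\ne i$. Its mean over $B_i\times B_i$ is $(2\pi)^{-1}\log(1/r_i)+R(x_i)+O(1)$. Since $\|v^N\|_{L^2}^2=\langle\tom^N,G\tom^N\rangle$, we get (ii).

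The difference $K(x,x_i)-[K(x,\cdot)]_{B_i}$ vanishes outside $B_i$ and is bounded by $1/(2\pi|x-x_i|)$. Hence $\|u^N-v^N\|_{L^p}^p\le C_p\sum_iN^{-p}r_i^{2-p}\le C_pN^{-p/2}$, which is (iii).

Point (iv) follows from \eqref{theta}. For (v), observe that $r_i[|w|]_{B_i}\le\|w\|_{L^2(B_i)}$ and that the discs are disjoint.
\end{proof}

\begin{lem}\label{lem:stress}
Let $\xi\in L^\infty(D)$ and $w=K\xi$. If $\varphi\in W^{2,\infty}(D)$ vanishes on $\partial D$, then
\[
\Big|\int_D\xi\,w\cdot\nabla\varphi\Big|\le C\|\nabla^2\varphi\|_{L^\infty}\|w\|_{L^2}^2 .
\]
\end{lem}

\begin{proof}
As $\int w\cdot\nabla\varphi=0$, we may assume on the torus that $\xi$ has zero mean. Then $\xi w^\perp=\mathrm{div}(w\otimes w)-\nabla|w|^2/2$. The fields $w$ and $b=-\nabla^\perp\varphi$ are divergence free and tangent to the boundary. Therefore
\[
\int\xi\,w\cdot\nabla\varphi=-\int\xi\,w^\perp\cdot b=\int w\otimes w:\nabla b . \qedhere
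\]
\end{proof}

\section{Main estimate on close encounters}\label{sec:close}

We first bound $\cS$ at a fixed time.

\begin{lem}\label{lem:static}
We have $\int_{D^N}e^{\cS/28}\,d\lambda^{\otimes N}\le C^N$.
\end{lem}

\begin{proof}
Put $\ell(s)=\log_+(N^{-1/2}/s)$. Let $d_i=\min_{j\ne i}|x_i-x_j|$ and $d_i^<=\min_{j<i}|x_i-x_j|$, with $d_1^<=\infty$. For each $i$, choose a nearest neighbour $j(i)$. If $j(i)<i$, then $d_i=d_i^<$. If $j(i)>i$, then $d^<_{j(i)}\le d_i$.

A point is a nearest neighbour of at most six others, because two such points are seen from it under an angle of at least $\pi/3$. Hence $\sum_i\ell(d_i)\le7\sum_i\ell(d_i^<)$, and
\[
\cS\le N\log4+\sum_i\big(\ell(d(x_i))+7\ell(d_i^<)\big).
\]
The $i$-th term depends only on $x_1,\dots,x_i$. For fixed $x_1,\dots,x_{i-1}$,
\[
\int e^{\ell(d_i^<)/2}\lambda(dx_i)\le1+C\sum_{j<i}\int_{|x|\le N^{-1/2}}\big(\sqrt N|x|\big)^{-1/2}dx\le C .
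\]
Also $\int e^{\ell(d(x))/14}\lambda(dx)\le C$. We apply the Cauchy--Schwarz inequality and integrate successively in $x_N,\dots,x_1$.
\end{proof}

A tight pair moves very fast, so a union bound over times would not suffice to control the supremum of $\cS$. Instead we use a substitute for $\cS$ which is insensitive to the fast motions.

\begin{proof}[Proof of Theorem \ref{th:main}-(i)]
Define
\[
\cS^\sharp(X)=\sum_i\Big(2\pi\max_{j\ne i}G(x_i,x_j)-2\pi R(x_i)-\frac12\log N\Big)_+ .
\]
This function is locally Lipschitz, and $|\cS-\cS^\sharp|\le CN$ by Lemma \ref{lem:green}-(ii).

We differentiate $G(x_i,x_j)$ and $R(x_i)$ along \eqref{ps}. The most singular terms vanish, since
\[
\nabla_xG(x,y)\cdot K(x,y)=0,\qquad\nabla R\cdot k=0 .
\]
There remain
\begin{equation}\label{dR}
\Big|\frac d{dt}R(x_i)\Big|\le\frac CN\sum_{j\ne i}J(x_i,x_j)
\end{equation}
and
\[
|\nabla_xG(x_i,x_j)\cdot\dot x_i|\le\frac CNJ(x_i,x_j)+\frac CN\sum_{l\ne i,j}\frac1{|x_i-x_j|\,|x_i-x_l|}.
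\]
As $G$ is symmetric, we deduce that $|\frac d{dt}\cS^\sharp(X(t))|\le\cJ(X(t))$ for a.e. $t$, where
\[
\cJ(X)=C\sum_{i\ne j}J(x_i,x_j)+C\sum_{i,j,l\ \mathrm{distinct}}\frac1{|x_i-x_j|\,|x_i-x_l|}.
\]
By Lemma \ref{lem:green}-(iii), $\|\cJ\|_{L^{4/3}(\lambda^{\otimes N})}\le CN^3$.

Let $c=1/112$, and let $T^*(X)$ be the lifetime of the solution. Then
\[
\sup_{t<T\wedge T^*}e^{c\cS^\sharp(X(t))}\le e^{c\cS^\sharp(X)}+c\int_0^{T}\one_{\{t<T^*\}}\big(e^{c\cS^\sharp}\cJ\big)(X(t))\,dt .
\]
The flow at time $t$ is injective and preserves volume on $\{T^*>t\}$. Integrating in $X$, and using the H\"older inequality and Lemma \ref{lem:static}, we obtain
\[
\int\sup_{t<T\wedge T^*}e^{c\cS^\sharp(X(t))}d\lambda^{\otimes N}\le\|e^{c\cS^\sharp}\|_{L^4}\big(1+T\|\cJ\|_{L^{4/3}}\big)\le(1+T)C^N .
\]
If $T^*\le T$, the solution leaves every compact set of configurations of distinct points of $D$, so that the supremum is infinite. Hence $T^*>T$ almost everywhere, and \eqref{expmom} follows.
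\end{proof}

\section{Consistency and stability}\label{sec:stab}

In this section, constants may also depend on a bound for $\|\omega\|_{L^\infty}$. We write $\psi=G\omega$ and $w=v^N-u$. Thus $\nabla\psi=u^\perp$ and $\cE=\|w\|_{L^2}^2$.

\begin{lem}\label{lem:consist}
Let $\omega$ be a Lipschitz solution, and let $L_t=1+\|\nabla u_t\|_{L^\infty}$. Along any solution of \eqref{ps}, for a.e. $t$,
\[
\Big|\frac d{dt}\langle\omega^N_t,\psi_t\rangle\Big|\le CL_t\Big(\cE_t+\frac1N\Big).
\]
\end{lem}

\begin{proof}
By \eqref{euler}, $\partial_t\psi(x)=\int\nabla_yG(x,y)\cdot u(y)\,\omega(y)\,dy$. In particular $\psi$ is $C^1$ in $(t,x)$, and
\[
\frac d{dt}\langle\omega^N,\psi\rangle=\frac1N\sum_im_i\,(\partial_t\psi+\dot x_i\cdot\nabla\psi)(x_i).
\]
We fix $t$ and freeze the radii $r_i$ at their values at that time. Near $(t,x_i)$, we write $\psi(x)=[\psi]_{B(x,r_i)}+\chi_i(x)$.

\vip
{\it Step 1. The remainders.} By \eqref{theta}, $\chi_i$ equals $\theta_{r_i}*\omega$ up to an additive constant. Hence $|\nabla\chi_i|\le Cr_i$, and by \eqref{euler},
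\[
|(\partial_t\chi_i+u\cdot\nabla\chi_i)(x_i)|=\Big|\int\nabla\theta_{r_i}(x_i-y)\cdot(u(x_i)-u(y))\,\omega(y)\,dy\Big|\le CLr_i^2 .
\]
Lemma \ref{lem:smear}-(i) gives $|\dot x_i-u(x_i)|\le[|w|]_{B_i}+Lr_i$. Therefore
\[
|(\partial_t\chi_i+\dot x_i\cdot\nabla\chi_i)(x_i)|\le Cr_i[|w|]_{B_i}+CLr_i^2 .
\]

{\it Step 2. The averaged terms.} The vectors $[u]_{B_i}$ and $[\nabla\psi]_{B_i}$ are orthogonal. By Lemma \ref{lem:smear}-(i) again,
\[
\dot x_i\cdot[\nabla\psi]_{B_i}=[w]_{B_i}\cdot[\nabla\psi]_{B_i}=[w\cdot\nabla\psi]_{B_i}+O\big(Lr_i[|w|]_{B_i}\big).
\]
We sum over $i$, and use Step 1, Lemma \ref{lem:smear}-(v) and $r_i^2\le1/N$. This gives
\[
\frac d{dt}\langle\omega^N,\psi\rangle=\int\tom^N\partial_t\psi+\int\tom^N\,w\cdot\nabla\psi+O\Big(L\sqrt{\frac{\cE}N}+\frac LN\Big).
\]

{\it Step 3. Conclusion.} Since $\nabla G\tom^N=(v^N)^\perp$ and $u\cdot\nabla\psi=0$,
\[
\int\tom^N\partial_t\psi=\int\omega\,u\cdot(v^N)^\perp=-\int\omega\,v^N\cdot\nabla\psi=-\int\omega\,w\cdot\nabla\psi .
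\]
The two integrals of Step 2 thus add up to $\int(\tom^N-\omega)\,w\cdot\nabla\psi$. This is $O(L\cE)$ by Lemma \ref{lem:stress}.
\end{proof}

\begin{prop}\label{prop:lip}
Let $\Sigma=\Sigma(X)<\infty$ and $0\le s\le T$. Let $\omega$ be a Lipschitz solution starting at time $s$. Then, for $t\in[s,T]$,
\[
\cE_t\le\Big(\cE_s+\frac CN+\frac{C\Sigma}{N^2}\Big)\exp\Big(C\int_s^tL_\tau\,d\tau\Big).
\]
\end{prop}

\begin{proof}
We have $\int v^N\cdot u=\langle\tom^N,\psi\rangle$. By Lemma \ref{lem:smear}-(iv),
\begin{equation}\label{expand}
\cE=\|v^N\|_{L^2}^2-2\langle\omega^N,\psi\rangle+\|u\|_{L^2}^2+O(1/N).
\end{equation}
Both $\|u\|_{L^2}$ and $\cH$ are conserved, and $r_i(s)\le N^{-1/2}$. Lemma \ref{lem:smear}-(ii) gives
\[
\|v^N_t\|_{L^2}^2-\|v^N_s\|_{L^2}^2=\frac1{2\pi N^2}\sum_im_i^2\log\frac{r_i(s)}{r_i(t)}+O\Big(\frac1N\Big)\le\frac{A^2\,\cS(X(t))}{2\pi N^2}+\frac CN .
\]
Together with Lemma \ref{lem:consist}, this yields
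\[
\cE_t\le\cE_s+\frac CN+\frac{C\Sigma}{N^2}+C\int_s^tL_\tau\Big(\cE_\tau+\frac1N\Big)d\tau .
\]
We conclude by the Gronwall lemma, applied to $\cE+1/N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}-(ii) and (iii)]
Point (iii) is Proposition \ref{prop:lip} with $s=0$.

For (ii), fix $s\in[0,T]$ and $\e\in(0,1/2]$. Let $\bar\omega$ be the smooth solution of \eqref{euler} which starts at time $s$ from $e^{\e^2\Delta}\omega_s$, where $\Delta$ is the Dirichlet or periodic Laplacian. Then
\[
\|\bar\omega\|_{L^\infty}\le\|\omega_0\|_{L^\infty},\qquad\|\bar\omega_s\|_{C^1}\le C/\e,\qquad\|\bar u_s-u_s\|_{L^2}\le C\e .
\]
The quantity $\|\nabla\bar\omega\|_{L^\infty}$ grows at most at the rate $\|\nabla\bar u\|_{L^\infty}$. By \eqref{logest} and the Gronwall lemma,
\[
1+\|\nabla\bar u_t\|_{L^\infty}\le C\log(1/\e)\qquad\hbox{for }t\in[s,s+1].
\]

Set $y_t=\cE_t+1/N+\Sigma/N^2$. We compare $v^N$ with $\bar u$ by Proposition \ref{prop:lip}, and $u$ with $\bar u$ by \eqref{L2stab}. For $s\le t\le\min\{s+1,T\}$, we obtain
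\[
y_t\le C(y_s+\e^2)\,\e^{-C_0(t-s)},
\]
where $C_0\ge1$ depends only on $D$, $A$ and $\|\omega_0\|_{L^\infty}$. The choice $\e^2=\min\{y_s,1/4\}$ gives
\[
y_t\le C\big(y_s+\sqrt{y_s}\big)\qquad\hbox{for }0\le t-s\le1/C_0 .
\]
We iterate this $n=\lceil C_0T\rceil$ times, starting from $y_0=\delta$. This proves (ii) with $\alpha=2^{-n}$.
\end{proof}

\section{The initial energy}\label{sec:init}

In this section all quantities are taken at time $0$. By Lemma \ref{lem:static} and \eqref{entineq}, under \eqref{chaosini} we have $\E\,\cS\le CN$. Hence
\begin{equation}\label{logr}
\E\Big[\frac1{N^2}\sum_i\log\frac1{r_i}\Big]\le\frac{C\log N}N .
\end{equation}

\begin{lem}\label{lem:iid}
Assume \eqref{chaosini} with $F_0^N=g_0^{\otimes N}$. Then $\E\,\cE_0\le C\log N/N$.
\end{lem}

\begin{proof}
The position marginal of $g_0$ has finite entropy, so that $G(x_1,x_2)$ is integrable. By independence,
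\[
\E[m_1m_2G(x_1,x_2)]=\|u_0\|_{L^2}^2=\E\langle\omega^N_0,\psi_0\rangle .
\]
We insert Lemma \ref{lem:smear}-(ii) into \eqref{expand} and take expectations. The terms of order $1$ cancel. We conclude with $R\le C$ and \eqref{logr}.
\end{proof}

\begin{lem}\label{lem:chaotic}
Under \eqref{chaosini}, $\cE_0\to0$ in probability.
\end{lem}

\begin{proof}
{\it Step 1. Reduction to close pairs.} Let $\xi=\tom^N_0-\omega_0$, so that $\cE_0=\iint G\,d\xi\,d\xi$. For small $\e>0$, put $\ell_\e(x)=\log_+(\e/|x|)$. Cutting off $G$ at the distance $\e^2$ from the diagonal, we can write $G=G'+G''$, where $G'$ is continuous on $\overline D^2$ and $|G''(x,y)|\le C\ell_\e(x-y)$.

By chaoticity, $\xi\to0$ weakly in probability, and its total variation is bounded. So the contribution of $G'$ tends to $0$ in probability. In the contribution of $G''$, the terms which involve $\omega_0$ are $O(\e^2)$. Points of $B_i$ and $B_j$ are at distance at least $|x_i-x_j|/2$. The remaining term is thus at most
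\[
\frac C{N^2}\sum_i\log\frac1{r_i}+\frac CN\sum_iW_i,\qquad W_i=\frac1N\sum_{j<i}\ell_{2\e}(x_i-x_j).
\]
The first sum tends to $0$ in probability by \eqref{logr}.

\vip
{\it Step 2. The close pairs.} Let $1\le L\le\e^{-2}$. Let $W_i'=W_i$ if at most $N/L$ indices $j<i$ satisfy $|x_i-x_j|\le2\e$, and $W_i'=0$ otherwise. By convexity of the exponential,
\[
e^{LW_i'}\le1+\frac LN\sum_{j<i}\frac{2\e}{|x_i-x_j|}\one_{\{|x_i-x_j|\le2\e\}}.
\]
Hence $\int e^{LW_i'}\lambda(dx_i)\le C$ for fixed $x_1,\dots,x_{i-1}$. Integrating successively and using \eqref{entineq}, we get
\[
\E\Big[\frac1N\sum_iW_i'\Big]\le\frac CL .
\]

By convexity, superadditivity and lower semicontinuity of the entropy, the position marginal of $g_0$ has finite entropy. In particular it has no atom. So for fixed $L$ and small enough $\e$, the following holds with probability tending to $1$: every disc of radius $2\e$ contains at most $N/L$ vortices. On this event $W_i=W_i'$ for all $i$. We conclude by letting $N\to\infty$, then $\e\to0$, then $L\to\infty$.
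\end{proof}

\section{The paths of the vortices}\label{sec:paths}

We need the exponential inequality for canonical $U$-statistics \cite[Proposition 2.3]{AG}; see also \cite{JW}. There are universal constants $c,C$ with the following property. Let $z_1,\dots,z_N$ be independent with law $g$. Let $\phi$ be bounded and symmetric, with $\int\phi(z,z')g(dz')=0$ for all $z$. Then
\begin{equation}\label{ustat}
\E\exp\Big(\frac c{\|\phi\|_\infty}\Big|\frac1N\sum_{i\ne j}\phi(z_i,z_j)\Big|\Big)\le C .
\end{equation}

\begin{proof}[Proof of Theorem \ref{th:paths}]
By Theorem \ref{th:main}-(i), the flow of \eqref{ps} is defined almost everywhere for all times, and it preserves volume. Write $z_i(t)=(m_i,x_i(t))$. Since $\Phi_t$ also preserves volume, $Z(m)$ does not depend on time. Hence
\[
\frac{dF^N_t}{dg_t^{\otimes N}}\big(z_1(t),\dots,z_N(t)\big)=e^{\Psi_t},\qquad\Psi_t=\sum_im_i\big(h_0(x_i(0))-h_t(x_i(t))\big).
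\]
In particular $\E\Psi_t=\Ent(F^N_t|g_t^{\otimes N})$.

\vip
{\it Step 1. The entropy.} The function $h_t$ is smooth, vanishes on $\partial D$, and solves $\partial_th+u\cdot\nabla h=0$. By Lemma \ref{lem:green}-(iv),
\[
-\dot\Psi=\sum_im_i\nabla h(x_i)\cdot(\dot x_i-u(x_i))=\frac1N\sum_{i\ne j}m_im_jQ_h(x_i,x_j)-\sum_im_i\,u\cdot\nabla h(x_i)+O(1).
\]
The vorticity of $g_t$ is $\omega_t$, and it is a smooth function of $h_t$. So $\omega\nabla h$ is the gradient of a function vanishing on $\partial D$, and it is orthogonal to divergence-free fields. Therefore
\[
\bar Q(x):=\int Q_h(x,y)\,\omega(y)\,dy=\frac12\,u\cdot\nabla h(x),\qquad\int\bar Q\,\omega=0 .
\]
The bounded symmetric kernel
\[
\phi_t(z,z')=mm'Q_h(x,x')-m\bar Q(x)-m'\bar Q(x')
\]
thus satisfies $\int\phi_t(z,z')g_t(dz')=0$, and
\[
-\dot\Psi_t=\frac1N\sum_{i\ne j}\phi_t(z_i(t),z_j(t))+O(1).
\]
The entropy inequality and \eqref{ustat} give $\E|\dot\Psi_t|\le C(1+\E\Psi_t)$. As $\Psi_0=0$, the Gronwall lemma yields
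\[
\E\sup_{t\le T}|\Psi_t|\le\int_0^T\E|\dot\Psi_t|\,dt\le C .
\]
This proves the first assertion.

For $L\ge1$, let $\cA=\{\sup_{t\le T}\Psi_t\le L\}$. Then $\Prob(\cA^c)\le C/L$. Moreover, for every $W\ge0$ and $t\le T$,
\begin{equation}\label{contig}
\E\big[\one_\cA\,W(z_1(t),\dots,z_N(t))\big]\le e^L\int W\,dg_t^{\otimes N}.
\end{equation}

{\it Step 2. The wall.} This step is not needed on the torus. Let $\eta=N^{-8}$ and $\beta=(\log\eta-2\pi R)_+$. By Lemma \ref{lem:green}-(i), $\beta$ is supported in $\{d\le C\eta\}$ and $\int\beta\le C\eta$. The position marginal of $g_t$ is bounded. By \eqref{dR}, \eqref{contig} and the H\"older inequality,
\[
\E\Big[\one_\cA\sum_i\sup_{t\le T}\beta(x_i(t))\Big]\le CN\eta+Ce^LN\eta^{1/4}\|J\|_{L^{4/3}}\le\frac{Ce^L}N .
\]
Hence there is an event $\cA'\subset\cA$, with $\Prob(\cA\setminus\cA')\le Ce^L/N$, on which $d(x_i(t))\ge c\eta$ for all $i$ and all $t\le T$.

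\vip
{\it Step 3. The velocities.} On $\cA'$, we have $N^{-1}\sum_i|\dot x_i-u_t(x_i)|\le W_t$, where
\[
W_t=\frac1N\sum_i\Big(\Big|\frac1N\sum_{j\ne i}m_jK(x_i,x_j)-u_t(x_i)\Big|+\frac{C\,\one_{\{d(x_i)\ge c\eta\}}}{N\,d(x_i)}\Big).
\]
We estimate $W_t$ under $g_t^{\otimes N}$. The last term has mean $O(\log N/N)$. In the first term we condition on $x_i$ and split $K$ at the distance $N^{-1/2}$. The inner part has $L^1$ norm $O(N^{-1/2})$, and the outer part has squared $L^2$ norm $O(\log N)$. By independence,
\[
\int W_t\,dg_t^{\otimes N}\le C\sqrt{\frac{\log N}N}.
\]
Since $u$ is Lipschitz, the Gronwall lemma and \eqref{contig} give
\[
\E\Big[\one_{\cA'}\frac1N\sum_i\sup_{t\le T}|x_i(t)-\Phi_t(x_i(0))|\Big]\le Ce^L\sqrt{\frac{\log N}N}.
\]
As $L$ is arbitrary, tightness follows. Finally, the pairs $(m_i,(\Phi_t(x_i(0)))_{t\le T})$ are independent and identically distributed. The law of large numbers gives the last assertion.
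\end{proof}

\section{Conclusion}\label{sec:concl}

\begin{proof}[Proof of Corollary \ref{cor:random}]
By \eqref{expmom} and \eqref{entineq}, $\E\,\Sigma\le CN(1+\tH(F_0^N))$. In particular $\Sigma<\infty$ a.s. for every $T$, and $\E\,\delta\le C\delta_N$. We conclude by Theorem \ref{th:main} and the concavity of $\delta\mapsto\delta+\delta^\alpha$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:jitter}]
Here $\tH(F_0^N)=\log(|D|/(\pi\eta^2))$. It suffices to show that $\cE_0\le2\cE(Y)+C/N$.

Put $\rho_i=r_i(Y)$. We have $|r_i(X)-\rho_i|\le\eta/2\le\rho_i/8$. Therefore $\tom^N(X)-\tom^N(Y)=\sum_if_i$, where $f_i$ has zero mean, is supported in $B(y_i,2\rho_i)$, and satisfies $\|f_i\|_{L^2}\le C/(N\rho_i)$. These discs are disjoint. The Poincar\'e inequality on each of them gives, for $\varphi\in H^1(D)$,
\[
\Big|\sum_i\int f_i\,\varphi\Big|\le\frac CN\sum_i\|\nabla\varphi\|_{L^2(B(y_i,2\rho_i))}\le\frac C{\sqrt N}\|\nabla\varphi\|_{L^2}.
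\]
Hence $\|v^N(X)-v^N(Y)\|_{L^2}\le CN^{-1/2}$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:chaos}]
We have $\E\,\Sigma\le CN$, and $\cE_0\to0$ in probability by Lemma \ref{lem:chaotic}. So $\delta\to0$ in probability. The first part of (i) follows from Theorem \ref{th:main} and \eqref{Lp}.

Taking the curl, we get $\langle\omega^N_t,\varphi\rangle\to\langle\omega_t,\varphi\rangle$ in probability for $\varphi\in C^\infty_c(D)$. On the torus we also use that the total circulation is constant in time and converges. By exchangeability, the expectation in (i) equals $\E\prod_l\langle\omega^N_t,\varphi_l\rangle+O(1/N)$. We conclude by dominated convergence.

Point (ii) follows from Corollary \ref{cor:random}, Lemma \ref{lem:iid} and \eqref{Lp}.

For (iii), note that \eqref{chaosini} holds with $A=a$, and that $\|\omega_t\|_{L^1}=a$. The empirical measure of $(m_i,x_i(t))$ takes values in the compact space of probability measures on $\{\pm a\}\times\overline D$. By (i), its limits in law are carried by measures $\delta_a\otimes\pi^++\delta_{-a}\otimes\pi^-$ such that $a(\pi^+-\pi^-)=\omega_t$ in $D$. This forces $a\pi^\pm\ge\omega_t^\pm$, and equality holds because the total masses agree. So $F^N_t$ is $g_t$-chaotic. Finally, both flows preserve volume, so that
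\[
\tH(F^N_t)=\tH(F^N_0)=\tH(g_0)=\tH(g_t). \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:clt}]
Put $\cB_s\phi=G(\nabla^\perp\omega_s\cdot\nabla\phi)$. Consider the space of functions in $C^{2,1/2}(\overline D)$ which vanish on $\partial D$. By the Schauder estimates, $\cB_s$ is bounded on this space, and so is composition with the flow. By Picard iteration, \eqref{adjoint} has a unique solution, which is bounded in this space for $s\le t\le T$.

Write $\phi=\varphi^t_s$, $\xi=\tom^N-\omega$ and $w=K\xi$. Then
\[
\frac d{ds}\langle\omega^N-\omega,\phi\rangle=-\langle\omega^N-\omega,\cB\phi\rangle+\frac1N\sum_im_i\nabla\phi(x_i)\cdot(\dot x_i-u(x_i)).
\]
By Lemma \ref{lem:smear}-(iv), the first term is $-\langle\xi,\cB\phi\rangle+O(1/N)$.

Since $u$ is smooth, Lemma \ref{lem:smear}-(i) gives $\dot x_i-u(x_i)=[w]_{B_i}+O(1/N)$. By Lemma \ref{lem:smear}-(v), the second term equals
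\[
\int\omega\,w\cdot\nabla\phi+\int\xi\,w\cdot\nabla\phi+O\Big(\sqrt{\frac\cE N}+\frac1N\Big).
\]
An integration by parts shows that $\int\omega\,w\cdot\nabla\phi=\langle\xi,\cB\phi\rangle$. By Lemma \ref{lem:stress}, the other integral is $O(\cE)$. Hence
\[
\Big|\frac d{ds}\langle\omega^N_s-\omega_s,\varphi^t_s\rangle\Big|\le C_\varphi\Big(\cE_s+\frac1N\Big),
\]
and \eqref{linearization} follows from Theorem \ref{th:main}-(iii).

For independent initial data, Lemma \ref{lem:iid} and $\E\,\Sigma\le CN$ give $\E\,\delta\le C\log N/N$. So $\sqrt N\,\delta\to0$ in probability. It remains to apply the classical central limit theorem to
\[
\sqrt N\,\langle\omega^N_0-\omega_0,\varphi^t_0\rangle=\frac1{\sqrt N}\sum_i\big(m_i\varphi^t_0(x_i(0))-\langle\omega_0,\varphi_0^t\rangle\big). \qedhere
\]
\end{proof}

\end{document}
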